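# Real-analytic Anosov–Katok diffeomorphisms on every closed manifold with a circle action

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a circle act analytically and non-trivially on a closed connected manifold of dimension at least two, preserving a volume form or a symplectic form. We construct real-analytic weakly mixing diffeomorphisms that preserve the form and whose only ergodic measures are the volume and the Dirac masses at the fixed points of the action. This gives analytic versions of the existence theorems of Anosov–Katok, Fathi–Herman and Le Roux–Seyfaddini, with no further hypothesis on the manifold.

## 1. Introduction

### Known results

Anosov and Katok [AK] introduced approximation by conjugation. They proved that every compact connected manifold of dimension at least two with a non-trivial circle action carries weakly mixing volume-preserving $C^\infty$ diffeomorphisms of zero entropy. For actions without fixed points, Fathi and Herman [FH] obtained minimal, uniquely ergodic diffeomorphisms. Fayad and Katok [FK1] obtained exactly three ergodic measures on the sphere, the disk and the annulus. Le Roux and Seyfaddini [LS] constructed Hamiltonian diffeomorphisms with finitely many ergodic measures on toric manifolds, and asked whether the toric hypothesis is necessary.

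The real-analytic version of the method is one of the main problems raised in [FK1, §7]. It has been carried out on the following manifolds.

* Tori: see Banerjee–Kunde [BK1], and the earlier skew products of Furstenberg [Fu].
* Odd-dimensional spheres: Fayad–Katok [FK2] and Farré [Fa]. The method of [FK2] extends to compact Lie groups and some of their homogeneous spaces.
* The annulus, the disk and the two-sphere: Berger [B1, B2]. Building on his work, Delaporte obtained ergodic examples on the disk and the sphere [D1], and examples with exactly three ergodic measures on all three surfaces [D2].

All these constructions use a complexification with many holomorphic automorphisms. Banerjee and Kunde [BK2] describe the case of arbitrary analytic manifolds as "an intractable problem".

### New results

Write $\mathbb T=\mathbb R/\mathbb Z$. Analytic means real-analytic. On a non-orientable manifold, a volume form means a positive density.

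**Theorem A.** *Let $M$ be a closed connected analytic manifold of dimension $d\ge2$. Let $\omega$ be an analytic volume form or an analytic symplectic form, and let $\mu$ be the associated probability measure. Let $(R_t)_{t\in\mathbb T}$ be a non-trivial analytic action preserving $\omega$, with fixed set $F$, possibly empty.*

*There is a complex neighbourhood $W$ of $M$ with the following property. For all $\alpha\in\mathbb T$ and $\varepsilon>0$ there is an $\omega$-preserving analytic diffeomorphism $f$ of $M$ that extends holomorphically to $W$, is $\varepsilon$-close to $R_\alpha$ on $W$, and satisfies:*

1. *$f$ fixes $F$ pointwise, and its ergodic invariant probability measures are exactly $\mu$ and the Dirac masses at points of $F$;*
2. *$f$ is weakly mixing for $\mu$;*
3. *$f^{N_i}\to\mathrm{id}$ uniformly for some $N_i\to\infty$, and $f$ has zero topological entropy.*

**Corollary B.** *Let $M$ be a closed connected analytic manifold of dimension at least two that admits a non-trivial smooth circle action. Then every analytic volume form on $M$ is preserved by a weakly mixing analytic diffeomorphism of zero entropy. If the action has no fixed point, this diffeomorphism can also be taken minimal and uniquely ergodic.*

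The first statement covers all spheres $S^d$, $d\geq 2$. The second covers every connected principal circle bundle over a closed manifold of positive dimension.

**Corollary C.** *A closed connected analytic symplectic manifold of positive dimension with an analytic Hamiltonian circle action having $\ell<\infty$ fixed points carries an analytic weakly mixing Hamiltonian diffeomorphism with exactly $\ell$ periodic points and exactly $\ell+1$ ergodic measures.*

For $S^2$ this recovers the sphere case of [D2], with weak mixing in addition. It applies to $\mathbb{CP}^n$ and all toric manifolds. It also applies to non-toric manifolds such as the Grassmannian of 2-planes in $\mathbb C^4$, which answers the question of [LS].

We do not treat manifolds with boundary, and we do not prescribe the rotation number.

### Method

We use conjugacies supported in small flow boxes, called plugs. The main step is Proposition 6. It says that a holomorphic map very close to a small rotation can be conjugated by approximately any plug, with an arbitrarily small loss in its domain of analyticity. The conjugacy itself need not extend to that domain.

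To prove it, we cut a complex box out of $W$, straighten the dynamics in the box, and glue the box back by a polynomial automorphism of $\mathbb C^d$. This automorphism must be close to the identity near the sides of the box and close to the plug on the real points. For a thin straight box the maximum principle obstructs this. The main new idea, Lemma 4, is that the obstruction disappears if the box is twisted along the complexified orbits.

We then apply Proposition 6 from the innermost conjugacy outwards. A Markov chain argument shows that plugs suffice to control every orbit.

Several ideas come from earlier work. Absorbing errors in a deformation of the complex structure is due to Berger [B2]. Gluing through Fatou coordinates, from the inside out, follows Yoccoz's inverse renormalization [Y]; see [BGH] for a smooth analogue in higher dimension. Approximation by shears is the Andersén–Lempert technique [AL], and Lemma 5 is akin to the approximation theorem of [B1]. The passage from circle averages to invariant measures is as in [FK1, LS].

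## 2. Charts and plugs

### Setting

Let $p\in\{2,d\}$ be the degree of $\omega$. If $M$ is not orientable, $\omega$ and its primitives are twisted by the orientation bundle; this changes nothing below.

The components of $F$ are submanifolds of codimension at least two, and there are finitely many isotropy groups. Call an integer $q\ge2$ *admissible* if it is coprime to the orders of all finite isotropy groups. For admissible $q$, the fixed set of $R_{1/q}$ is $F$.

Approximate a smooth equivariant embedding by an analytic map [Gr] and average over $\mathbb T$. This lets us assume that $M\subset\mathbb R^D$ and that $R$ is the restriction of an orthogonal representation. Let $M_{\mathbb C}\subset\mathbb C^D$ be a small complexification of $M$, and put
$$W_r=\{z\in M_{\mathbb C}:|\operatorname{Im}z|<r\}.$$

Fix $r_*>0$ small. For $r\le r_*$, the domains $W_r$ are Stein, relatively compact in $M_{\mathbb C}$, and invariant under $R$ and complex conjugation. They deformation retract to $M$. The form $\omega$ extends holomorphically near $\overline{W}_{r_*}$. The nearest-point projection onto $M$ complexifies to an equivariant holomorphic retraction onto $M_{\mathbb C}$, defined near $\overline W_{r_*}$ in $\mathbb C^D$.

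A map is *real* if it commutes with complex conjugation. We write $J_0$ for the standard complex structure. On $\mathbb C^d=\mathbb C\times\mathbb C^{d-1}$ we use coordinates $(\theta,b)$, and we set $S_t(\theta,b)=(\theta+t,b)$ for $t\in\mathbb R$.

### Angle charts

An *angle chart* consists of the following data:

* an open set $O\subset\mathbb C^d$, invariant under conjugation and all $S_t$, on which $\operatorname{Im}\theta$ and $b$ are bounded;
* a real local biholomorphism $j:O\to W_{r_*}$;
* a real entire function $v(b)$;
* the order $k$ of some finite isotropy group.

They must satisfy four conditions.

**(A1)** $j\circ S_t=R_t\circ j$, and $\omega_0:=j^*\omega$ has constant coefficients.

**(A2)** If $j(\theta,b)=j(\theta',b')$, then $\theta-\theta'\in\frac1k\mathbb Z$ and $v(b)=v(b')$. If moreover $\theta=\theta'$, then $b=b'$.

**(A3)** For $r<r_*$, the set $\{0\le\operatorname{Re}\theta\le1,\ \operatorname{Re}v\ge0\}\cap j^{-1}(\overline W_r)$ is compact.

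**(A4)** The map $j$ is null-homotopic.

The *base* of the chart is $U=\{b\in\mathbb R^{d-1}:(0,b)\in O,\ v(b)>0\}$.

**Lemma 1.** *If $r_*$ is small enough, every $x\in M\setminus F$ lies in $j(\mathbb R\times U)$ for some angle chart. For this chart there is a non-constant real entire function $\lambda(b)$ such that $j^\lambda(\theta,b)=j(\theta+\lambda(b),b)$ is also an angle chart, with the same base.*

Note that $r_*$ does not shrink as $x$ approaches $F$.

*Proof.* The slice theorem and the equivariant Moser argument hold in the analytic category. They give one of two models near each orbit.

*A non-fixed orbit with isotropy of order $k$.* There is an analytic covering $j$ from $\mathbb R\times\{|b|<3\epsilon\}$ onto a neighbourhood of the orbit, satisfying (A1). Its deck group is generated by $(\theta,b)\mapsto(\theta+1/k,\sigma b)$, with $\sigma$ orthogonal. For small $\eta<\epsilon$, it extends to a holomorphic covering onto its image, with the same deck group, on the convex set
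$$O^*=\{|\operatorname{Re}b|<2\epsilon,\ |\operatorname{Im}(\theta,b)|<\eta\}.$$

Put $O=O^*\cap j^{-1}(W_{r_*})$ and $v=\epsilon^2-\sum b_i^2$. For small $r_*$ we have $|\operatorname{Im}(\theta,b)|<\eta/2$ on $O$. Also, $\operatorname{Re}v\ge0$ forces $|\operatorname{Re}b|^2\le2\epsilon^2$. This gives (A3), and (A2) is clear. This chart serves all points with $|b|<\epsilon$.

*A fixed point.* There are analytic coordinates $w$, $|w|<3\epsilon$, in which the action is linear and orthogonal and $\omega$ is constant. The space $\mathbb R^d$ is the orthogonal sum of the fixed subspace and of invariant planes. In the symplectic case we take the action unitary, so that this sum is also $\omega$-orthogonal. For small $\eta<\epsilon$, the coordinates extend to
$$V=\{|\operatorname{Re}w|<2\epsilon,\ |\operatorname{Im}w|<\eta\}.$$
For small $r_*$ we have $|\operatorname{Im}w|<\eta/2$ on $V\cap W_{r_*}$.

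Let $x$ be non-fixed with $|w(x)|<\epsilon/2$. Choose one of the planes in which $x$ has a non-zero component. Write $w=(w_1,w_2,w')$, where $R_t$ rotates $(w_1,w_2)$ by $2\pi kt$ and acts on $w'$ by $A_t$. Put
$$P=w_1^2+w_2^2,\qquad u=\sum w_i^2,\qquad \delta=\tfrac12P(x)e^{-\Lambda u(x)},\qquad v=Pe^{-\Lambda u}-\delta .$$
On $V\cap\{|\operatorname{Re}w|\ge3\epsilon/2\}$ we have $\operatorname{Re}u>\epsilon^2>u(x)$. Hence $\operatorname{Re}v<0$ there if $\Lambda$ is large. So $V\cap\overline W_r\cap\{\operatorname{Re}v\ge0\}$ is compact for $r<r_*$. Moreover $v(x)>0$.

On $V\cap W_{r_*}\cap\{\operatorname{Re}v>-\delta/2\}$, the function $\sqrt P=e^{\Lambda u/2}\sqrt{v+\delta}$ is holomorphic and bounded away from zero. Define $\theta$, modulo $1/k$, and then $y$, by
$$w_1+iw_2=\sqrt P\,e^{2\pi ik\theta},\qquad y=A_{-\theta}w'.$$
In the volume case, $\omega=d\theta\wedge dI\wedge dy_1\wedge\dots\wedge dy_{d-2}$ with $I=cP$ and $c\neq0$. In the symplectic case, $\omega=d\theta\wedge dI+\omega'$, where $\omega'$ is a constant form in $y$ and $I$ is $cP$ plus a quadratic form in $y$.

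Set $b=(I,y)$. Then $P$ and $u$ are polynomials in $b$, so $v$ is entire in $b$. Let $O$ be the set of all $(\theta,b)$ obtained in this way, and let $j(\theta,b)=w$. Conditions (A1)–(A3) hold.

Finitely many of the sets $\{|b|<\epsilon\}$ and $\{|w|<\epsilon/2\}$ cover $M$. We choose $r_*$ for these finitely many models. In both cases $j$ factors through a contractible set mapping into a fixed tube, and the inclusion of $W_{r_*}$ in that tube is a homotopy equivalence. This gives (A4).

In the volume case take $\lambda=v$. In the symplectic case take the linear function with $d\lambda=\iota_{\partial_\theta}\omega_0$. In both models $\lambda$ is constant on the fibres of $j$, and $(j^\lambda)^*\omega$ has constant coefficients. Thus $j^\lambda$ is an angle chart. ∎

### Plugs

Fix an angle chart and an admissible $q$, and put $L=1/(kq)$. For a real polynomial $\tau$ and a number $a>0$, define the *twisted angle* and the *box*
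$$\vartheta=\theta/L-\tau(v(b)/a),\qquad B=\{z\in O:|\operatorname{Re}\vartheta|<\tfrac12,\ \operatorname{Re}v>0\}.\tag{1}$$

The map $j$ is injective on $B$, and the $q$ sets $R_{i/q}\,j(B)$ are pairwise disjoint. Indeed, suppose $j(\theta+i/q,b)=j(\theta',b')$ with $(\theta,b),(\theta',b')\in B$. By (A2), $\vartheta-\vartheta'+ik\in q\mathbb Z$, where $i$ is the integer index. Hence $\vartheta=\vartheta'$ and $q$ divides $i$. It follows that $\theta=\theta'$ and $b=b'$.

Let $\Pi$ be a constant real bivector, viewed as an antisymmetric map from covectors to vectors. In the symplectic case we take $\Pi=\omega_0^{-1}$. In the volume case $\Pi$ is arbitrary. Every vector field $X_\psi=\Pi\,d\psi$ preserves $\omega_0$.

Take $\psi\in C_c^\infty\big((-L/8,L/8)\times U\big)$, and let $h^0$ be the time-one map of $X_\psi$. Transport $h^0$ to $M$ by each of the maps $R_{i/q}\circ j$. The $q$ copies have disjoint supports, by the computation above with $\tau=0$. Their product $h$ is called a **plug of order $q$**.

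A plug of order $q$ is smooth, preserves $\omega$, commutes with $R_{1/q}$, and is the identity near $F$. Each circle orbit spends at most a fraction $kq\cdot L/4=1/4$ of its time in the support of $h$.

## 3. Straightening complex structures and dynamics

In the next lemma, $Y$ is a Stein open subset of either $W_{r_*}$ or $(\mathbb C/t\mathbb Z)\times\mathbb C^{d-1}$, with $t>0$. In the second case $\omega$ stands for $\omega_0$. We assume that $Y$ is invariant under the finite group $\Gamma$ generated by conjugation and, in the first case, by $R_{1/q}$.

**Lemma 2.** *Let $J_n$ be integrable complex structures on $Y$, and let $\omega_n$ be closed $J_n$-holomorphic $p$-forms. Suppose that:*

* *$(J_n,\omega_n)$ transforms under $\Gamma$ in the same way as $(J_0,\omega)$;*
* *$\omega_n-\omega$ is exact;*
* *$(J_n,\omega_n)\to(J_0,\omega)$ in $C^\infty_{\rm loc}$.*

*Let $Y_0\Subset Y$ be open and invariant. For large $n$ there are $\Gamma$-equivariant holomorphic embeddings $\Psi_n:(Y_0,J_n)\to(Y,J_0)$ with $\Psi_n^*\omega=\omega_n$ and $\Psi_n\to\mathrm{id}$ in $C^\infty$.*

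*Proof.* We use Hörmander's estimate [De, Ch. VIII]. Let a Stein manifold carry a Kähler form $\varpi$ and a weight $\phi$ with $i\partial\bar\partial\phi+\operatorname{Ric}\varpi\ge\varpi$. Then every $\bar\partial$-closed $(0,1)$-form $\gamma\in L^2(e^{-\phi})$ equals $\bar\partial u$ for some $u$ with $\|u\|\le\|\gamma\|$.

Choose an invariant strictly plurisubharmonic exhaustion $\phi$ of $Y$, and sublevel sets $Y_1,Y_2,Y_3$ with $Y_0\Subset Y_1\Subset Y_2\Subset Y_3\Subset Y$. For large $n$, $\phi$ is strictly $J_n$-plurisubharmonic near $\overline Y_3$, so $(Y_3,J_n)$ is Stein. The estimate applies there with $\varpi=i\partial_{J_n}\bar\partial_{J_n}\phi$ and weight $C\phi$, where $C$ does not depend on $n$.

Let $\iota$ be the inclusion of $Y$ in $\mathbb C^D$, or in $(\mathbb C/t\mathbb Z)\times\mathbb C^{d-1}$. We obtain vector-valued solutions of $\bar\partial_{J_n}u_n=\bar\partial_{J_n}\iota$ with $u_n\to0$ in $L^2(Y_3)$. By interior elliptic estimates, $u_n\to0$ in $C^\infty$ near $\overline Y_2$. Average $u_n$ over $\Gamma$. Then $\iota-u_n$, followed in the first case by the retraction onto $M_{\mathbb C}$, is an equivariant $J_n$-holomorphic embedding $\Psi_n'$ of $Y_2$ tending to the identity.

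The forms $\omega_n'=(\Psi'_n)_*\omega_n$ are holomorphic on $Y_1$, are cohomologous to $\omega$, and tend to $\omega$. On a Stein manifold, holomorphic forms compute de Rham cohomology. So the image of $d$ on holomorphic $(p-1)$-forms consists of the closed holomorphic $p$-forms with zero periods, and it is a closed subspace. By the open mapping theorem, $\omega_n'-\omega=d\beta_n$ with holomorphic $\beta_n\to0$.

Average $\beta_n$ over $\Gamma$, and define vector fields $V_s$ by $\iota_{V_s}(\omega+s\,d\beta_n)=-\beta_n$. Their time-one map $m_n$ is equivariant, tends to the identity on compact subsets of $Y_1$, and satisfies $m_n^*\omega_n'=\omega$. Take $\Psi_n=m_n^{-1}\circ\Psi'_n$. ∎

Now fix an angle chart and $r<r_*$, and put
$$O_r=\{z\in O:\operatorname{Re}v>0,\ j(z)\in W_r\}.$$
On any compact subset of $O_r$, a map close enough to $R_t$ lifts through $j$ to a map close to $S_t$. We denote the lift by the same letter.

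**Lemma 3 (Fatou coordinates).** *Fix $t>0$ and a conjugation-invariant open set $B'\Subset O_r$. Let $g_n:W_r\to M_{\mathbb C}$ be real holomorphic $\omega$-preserving maps converging uniformly to $R_t$. For large $n$ there are real holomorphic maps $\kappa_n:B'\to\mathbb C^d$ such that*
$$\kappa_n^*\omega_0=\omega_0,\qquad \kappa_n\to\mathrm{id}\ \text{ in }C^\infty,\qquad \kappa_n\circ g_n=S_t\circ\kappa_n\ \text{ on }B'\cap g_n^{-1}B'.$$

*Proof.* The quotient $Y=O_r/S_{t\mathbb Z}$ is Stein. Indeed, by (A3),
$$(\operatorname{Im}\theta)^2+|b|^2+\frac1{\operatorname{Re}v}+\frac1{r^2-|\operatorname{Im}j|^2}$$
is a strictly plurisubharmonic exhaustion. Choose sublevel sets $Y_0\Subset Y_1$ such that $Y_0$ contains the image of $\overline{B'}$.

Write $g=g_n$. Each formula below involves boundedly many iterates on a given compact subset of $O_r$, so it makes sense there for large $n$.

Let $\chi(\operatorname{Re}\theta)\ge0$ be smooth, supported in $[-t,t]$, and positive on $[-2t/3,2t/3]$. Put
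$$\kappa'_n(z)=\frac{\sum_i\chi(g^iz)\,S_{-it}(g^iz)}{\sum_i\chi(g^iz)},$$
where the sums run over the integers $i$ with $|\operatorname{Re}\theta(z)+it|\le3t$. This map is smooth and real, tends to the identity, and satisfies $\kappa_n'g=S_t\kappa_n'$. Therefore $(\kappa_n')_*(J_0,\omega_0)$ is $S_t$-invariant. It descends to a pair $(J_n,\omega_n)$ on $Y_1$ tending to $(J_0,\omega_0)$.

We check that $\omega_0$ and $\omega_n$ are both exact on $Y_1$. Since $p\ge2$, the constant form $\omega_0$ has a primitive $\eta$ whose coefficients are linear in $b$. This primitive descends to $Y_1$.

Next, join $R_t$ to $g$ by a short homotopy on a tube slightly smaller than $W_r$, and let $\mathcal H$ be the associated homotopy operator on forms. The form $\mathcal H\omega$ is closed, because both maps preserve $\omega$. By (A4), $j^*\mathcal H\omega$ is exact. Hence
$$g^*\eta-\eta=d\mathcal H\eta+j^*\mathcal H\omega=d\gamma$$
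for some smooth form $\gamma$.

Write $1=\chi_-+\chi_+$ with smooth functions, where $\chi_-=0$ for $\operatorname{Re}\theta\ge t$ and $\chi_+=0$ for $\operatorname{Re}\theta\le-t$. Put
$$\zeta=\sum_{i\ge0}(g^i)^*(\chi_-\gamma)-\sum_{i<0}(g^i)^*(\chi_+\gamma),$$
stopping each sum once the orbit has left the support of its cutoff. Then $\zeta-g^*\zeta=\gamma$. So $\eta+d\zeta$ is a $g$-invariant primitive of $\omega_0$. Its push-forward by $\kappa_n'$ descends to a primitive of $\omega_n$.

Lemma 2 now gives maps $\Psi_n$ on $Y_0$. Lift them to maps $\widetilde\Psi_n$ near the identity that commute with $S_t$, and set $\kappa_n=\widetilde\Psi_n\circ\kappa_n'$. ∎

## 4. Twisting the box

The next lemma keeps the polynomial hull of the sides of the box away from the support of the plug. It works however tall the box is in the imaginary directions.

**Lemma 4.** *Let $s\ge4$ and $\Omega=\{(\theta,v)\in\mathbb C^2:|\operatorname{Im}\theta|<s,\ |v|<s\}$. There are a real polynomial $\tau$ with $|\tau|<1/24$ on $[-s,s]$, and a continuous plurisubharmonic function $\varrho\ge0$ on $\Omega$, such that:*

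* *$\varrho=0$ wherever $|\operatorname{Re}(\theta-\tau(v))|\ge1/3$ or $\operatorname{Re}v\le1$;*
* *$\varrho>0$ at the real points with $|\theta|\le1/8$ and $v\ge3$.*

*Proof.* Put $C_0=\cosh(10\pi s)$. Choose a smooth function $\phi:\mathbb R\to[1/4,\infty)$ equal to $C_0+1$ on $(-\infty,2]$ and to $1/4$ on $[3,\infty)$. Put $C_1=\sup|\phi''|$, and choose $\rho\in(0,1)$ with $C_1\rho^2\le1/8$.

The compact sets
$$E_0=\{|v|\le s,\ \operatorname{Re}v\le1\}\cup[-s,s],\qquad E_\pm=\{|v|\le s,\ \operatorname{Im}v=\pm\rho,\ \operatorname{Re}v\ge\tfrac32\}$$
are disjoint, and their union has connected complement. By Runge's theorem there is a polynomial $\tau$ that is within $1/24$ of $0$ on $E_0$ and of $\pm10s\sqrt{-1}$ on $E_\pm$. Averaging it with $\overline{\tau(\bar v)}$ makes it real.

Let $x$ and $y$ be the real and imaginary parts of $\theta-\tau(v)$. On $\Omega$ we have
$$\operatorname{Re}v\le1\ \Rightarrow\ |y|<2s,\qquad\qquad v\in E_\pm\ \Rightarrow\ |y|>5s.\tag{2}$$

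On $\Omega_1=\Omega\cap\{|y|<5s\}$ define
$$\varrho_1=\max\big(0,\ \cos(2\pi x)\cosh(2\pi y)-\phi(\operatorname{Re}v)+C_1(\operatorname{Im}v)^2\big)$$
where $|x|<1/2$ and $|\operatorname{Im}v|<\rho$, and $\varrho_1=0$ elsewhere. The expression inside the maximum is plurisubharmonic: its first term is pluriharmonic, and the rest is subharmonic in $v$. It can be positive only if $|x|<1/4$ and $\operatorname{Re}v>2$. By (2), no point of $\Omega_1$ has $\operatorname{Re}v\ge2$ and $|\operatorname{Im}v|=\rho$. So the extension by zero is continuous and plurisubharmonic on $\Omega_1$. Also $\varrho_1\le C_0$.

On $\Omega$ define
$$\varrho_2=\max\big(0,\ \cos(\tfrac{3\pi}2x)\cosh(\tfrac{3\pi}2y)-\cosh(3\pi s)\big)$$
where $|x|<1/3$, and $\varrho_2=0$ elsewhere. This function is continuous and plurisubharmonic, and it vanishes for $|y|\le2s$. It is at least $1$ when $|x|\le1/4$ and $|y|\ge4s$. Hence $C_0\varrho_2\ge\varrho_1$ for $4s\le|y|<5s$.

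We may therefore define a plurisubharmonic function on $\Omega$ by
$$\varrho=\max(\varrho_1,C_0\varrho_2)\ \text{ on }\Omega_1,\qquad \varrho=C_0\varrho_2\ \text{ on }\{|y|>4s\}.$$
The first required property follows from the definitions and (2). At a real point with $|\theta|\le1/8$ and $v\ge3$, we have $|x|\le1/6$ and $y=0$. Thus $\varrho_1\ge\frac12-\frac14>0$. ∎

**Lemma 5.** *Let $K\subset\mathbb C^d$ be compact and conjugation-invariant. Let $\psi\in C_c^\infty(\mathbb R^d,\mathbb R)$ have support disjoint from the polynomial hull $\widehat K$, and let $h^0$ be the time-one map of $X_\psi$. There are real polynomial automorphisms $H_n$ of $\mathbb C^d$ preserving $\omega_0$ such that $H_n\to\mathrm{id}$ uniformly on a fixed neighbourhood of $K$, and $H_n\to h^0$ in $C^\infty_{\rm loc}(\mathbb R^d)$.*

*Proof.* We first find real entire functions $\psi_n$ that tend to $0$ near $K$ and to $\psi$ in $C^\infty_{\rm loc}(\mathbb R^d)$.

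For each $x\in\operatorname{supp}\psi$ there is a polynomial $Q$ with $Q(x)=5$ and $|Q|<1$ on $K$. Symmetrizing makes $Q$ real. By a partition of unity we may assume, for this first step, that one such $Q$ exceeds $4$ on $\operatorname{supp}\psi$.

Choose $\Lambda>0$ and a neighbourhood $N$ of $K$ on which $|Q|<1$ and $|\operatorname{Im}z|<\Lambda$. Let $\chi\in C_c^\infty((3\Lambda,\infty))$ equal $1$ on $\Lambda Q(\operatorname{supp}\psi)$. Set
$$\psi_n(z)=\Big(\frac n\pi\Big)^{\frac{d+1}2}\int_{\mathbb R^{d+1}}\psi(x)\chi(w)\exp\Big(-n\sum_l(z_l-x_l)^2-n(\Lambda Q(z)-w)^2\Big)\,dx\,dw .$$
This is the Gaussian regularization of $\psi(x)\chi(w)$, restricted to the graph of $\Lambda Q$. So $\psi_n\to\psi$ in $C^\infty_{\rm loc}(\mathbb R^d)$. For $z\in N$, the exponent has real part at most $-n(4\Lambda^2-2\Lambda^2)$. So $\psi_n\to0$ uniformly on $N$.

Truncating Taylor series, we may take the $\psi_n$ to be real polynomials. The time-one maps of $X_{\psi_n}$ then tend to the identity on a smaller neighbourhood of $K$, and to $h^0$ in $C^\infty_{\rm loc}(\mathbb R^d)$.

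A real polynomial is a linear combination of powers $\ell^m$ of real linear forms. Since $\ell(\Pi\,d\ell)=0$, the flow of $X_{\ell^m}$ consists of the shears
$$z\mapsto z+tm\,\ell(z)^{m-1}\Pi\,d\ell .$$
These are real polynomial automorphisms preserving $\omega_0$. By the Lie–Trotter formula, compositions of such shears converge to the time-one map of $X_{\psi_n}$, locally uniformly on its open domain of definition in $\mathbb C^d$. By Cauchy's estimates, all derivatives converge too. A diagonal choice gives the $H_n$. ∎

## 5. Inserting a plug

Let $q$ be admissible and $r<r_*$. Denote by $\mathcal N(\alpha,q,r,\varepsilon)$ the set of $\omega$-preserving analytic diffeomorphisms $g$ of $M$ that commute with $R_{1/q}$ and extend holomorphically to $W_r$ with
$$\sup_{W_r}|g-R_\alpha|<\varepsilon .$$
For small $\varepsilon$, the identity theorem shows that the extension takes values in $M_{\mathbb C}$, is real, preserves $\omega$, and commutes with $R_{1/q}$.

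**Proposition 6.** *Let $h$ be a plug of order $q$, and let $\mathcal U$ be a $C^\infty$-neighbourhood of $h$. Let $\alpha\in\frac1q\mathbb Z$, $0<r'<r<r_*$ and $\varepsilon>0$. For every sufficiently small $t>0$ there is $\delta>0$ with the following property.*

*For every $g\in\mathcal N(\alpha+t,q,r,\delta)$ there is an analytic $\omega$-preserving diffeomorphism $c\in\mathcal U$, commuting with $R_{1/q}$, such that*
$$c\,g\,c^{-1}\in\mathcal N(\alpha,q,r',\varepsilon).$$

*Proof.* The isometry $R_\alpha$ commutes with $g$ and with any such $c$, so we may assume $\alpha=0$. Let $j,\psi,h^0$ be the data defining $h$. Fix radii $r'<r_2<r_1<r$.

**Step 1: the box.** Choose $a>0$ with $v\ge3a$ on $\operatorname{supp}\psi$. Choose a convex domain $\mathcal C=\{|\operatorname{Im}\theta|<C,\ |b|<C\}$ containing $\overline O$. Take $s$ so large that $(\theta,b)\mapsto(\theta/L,v(b)/a)$ maps $\mathcal C$ into the domain $\Omega$ of Lemma 4. With the polynomial $\tau$ of that lemma, define $\vartheta$ and $B$ by (1). We identify $B$ with $j(B)$.

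The set $B$ is bounded and contains $\operatorname{supp}\psi$. Let $K$ be the closure in $\mathbb C^d$ of
$$\{z\in B:|\operatorname{Re}\vartheta|\ge\tfrac13\ \text{ or }\ \operatorname{Re}v\le a\}.$$
The function $\varrho(\theta/L,v/a)$ is plurisubharmonic on $\mathcal C$, vanishes on $K$, and is positive on $\operatorname{supp}\psi$. Since $\mathcal C$ is convex, it is pseudoconvex and Runge. So $\widehat K$ equals the plurisubharmonic hull of $K$ in $\mathcal C$ [Hö, Theorem 4.3.4]. Hence $\widehat K\cap\operatorname{supp}\psi=\emptyset$, and Lemma 5 gives automorphisms $H_n$.

Put $\beta=\beta_1(\operatorname{Re}\vartheta)\,\beta_2(\operatorname{Re}v/a)$, with smooth cutoffs as follows:

* $\beta_1$ has compact support in $(-\frac12,\frac12)$ and equals $1$ on $[-\frac13,\frac13]$;
* $\beta_2$ vanishes near $(-\infty,0]$ and equals $1$ on $[1,\infty)$.

By (A3), $Z=\operatorname{supp}\beta\cap j^{-1}(\overline W_{r_1})$ is a compact subset of $B\cap O_r$. It contains $\operatorname{supp}\psi$. Choose a compact neighbourhood $Z'$ of $Z$ and an open set $B'$, both conjugation-invariant, with $Z'\subset B'\Subset B\cap O_r$.

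All these objects are now fixed. From here on, *close* means as close as we wish, provided that $n$ is large, then $t$ is small in terms of $n$, and then $\delta$ is small in terms of $n$ and $t$.

**Step 2: a new complex structure.** Lemma 3 gives a Fatou coordinate $\kappa$ for $g$ on $B'$, close to the identity. Put
$$\gamma=H_n\circ\kappa,\qquad \Sigma=H_n\circ S_t\circ H_n^{-1},\qquad E=\beta\cdot\mathrm{id}+(1-\beta)\gamma .$$
Then $\gamma g=\Sigma\gamma$. The map $\Sigma$ is entire, real and $\omega_0$-preserving. It is close to the identity on any fixed bounded set, because $t$ is chosen after $n$.

The support of $1-\beta$ in $B'$ lies in $K$, and $H_n$ is close to the identity near $K$. Therefore $E$ is $C^\infty$-close to the identity on $B'$. We write $E^{-1}$ for its inverse near $Z'$.

Define a pair $(J,\omega')$ on $W_{r_1}$ as follows. On $B'$ it is $E^*(J_0,\omega_0)$. On the other sets $R_{i/q}B'$ it is defined by equivariance. Off the $q$ copies of $Z$ it is $(J_0,\omega)$.

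These definitions agree. Indeed, on $(B'\setminus Z)\cap W_{r_1}$ we have $E=\gamma$, and $\gamma$ is holomorphic and preserves $\omega_0$. So $J$ is integrable, and $\omega'$ is closed and $J$-holomorphic. The pair $(J,\omega')$ is $C^\infty$-close to $(J_0,\omega)$. It transforms in the same way under conjugation and $R_{1/q}$.

**Step 3: new dynamics.** Define $G:W_{r_2}\to W_{r_1}$ by $G=E^{-1}\Sigma E$ on $Z'$, by equivariance on the other copies of $Z'$, and by $G=g$ elsewhere.

For $z\in W_{r_2}$ near $\partial Z'$, both $z$ and $g(z)$ lie in $B'\setminus Z$. Hence
$$E(gz)=\gamma(gz)=\Sigma\gamma(z)=\Sigma E(z),$$
and the two formulas agree there. Thus $G$ is $J$-holomorphic, preserves $\omega'$, is real, commutes with $R_{1/q}$, and is close to the identity.

On $M$, define $c_0=E^{-1}\gamma$ on $Z'\cap M$. Extend it equivariantly to the other copies, and by the identity elsewhere. Since $E=\gamma$ off $Z$, this map is smooth.

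On real points, $\gamma$ is $C^\infty$-close to $h^0$, and $h^0$ preserves $Z'\cap M$. So $c_0$ is well defined, and it is a diffeomorphism $C^\infty$-close to $h$. The definitions give
$$c_0\,g=G\,c_0,\qquad c_0^*\omega'=\omega\qquad\text{on }M.$$
The same formulas extend $c_0$ to a map that is holomorphic from $J_0$ to $J$ on some neighbourhood of $M$.

**Step 4: straightening.** The map $c_0$ is isotopic to the identity. So $\omega'$ and $\omega$ are cohomologous on $M$, and hence on $W_{r_1}$. Lemma 2 gives a real equivariant holomorphic embedding $\Psi:(W_{r_2},J)\to(W_{r_1},J_0)$ that is $C^\infty$-close to the identity and satisfies $\Psi^*\omega=\omega'$. Being real, it preserves $M$.

Put $c=\Psi\circ c_0$. This is an analytic $\omega$-preserving diffeomorphism of $M$, commuting with $R_{1/q}$ and close to $h$. The map $cgc^{-1}=\Psi G\Psi^{-1}$ is holomorphic on $W_{r'}$ and close to the identity there. ∎

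### Towers

Let $\mathcal G$ be the group of smooth $\omega$-preserving diffeomorphisms of $M$ that preserve $F$. It contains all plugs. It also contains the maps $c$ of Proposition 6, since they commute with $R_{1/q}$.

Fix radii $0<\rho_1<\rho_2<\dots<r_*$. A *tower* is a sequence of sets
$$\mathcal N_n=\mathcal N(\alpha_n,q_n,\rho_n,\varepsilon_n),\qquad q_n\alpha_n\in\mathbb Z,$$
built one level at a time by the following rules.

1. We may decrease $\varepsilon_n$ and replace $q_n$ by any admissible multiple. Both operations shrink $\mathcal N_n$.
2. We choose any plug $h_n$ of order $q_n$, and any neighbourhood $\mathcal U_n$ of $h_n$ in $\mathcal G$. We always take $\mathcal U_n$ bounded in $C^1$.
3. We put $\alpha_{n+1}=\alpha_n+1/q_{n+1}$, where $q_{n+1}$ is any sufficiently large admissible multiple of $q_n$. Then we take $\varepsilon_{n+1}$ sufficiently small.

By Proposition 6, rule 3 ensures that each $g\in\mathcal N_{n+1}$ has a conjugate $cgc^{-1}\in\mathcal N_n$ with $c\in\mathcal U_n$. Put $\mathcal V_n=\mathcal U_1\circ\dots\circ\mathcal U_n$. For each $n$ this is an equicontinuous subset of $\mathcal G$.

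Given an infinite tower, start from $R_{\alpha_{m+1}}\in\mathcal N_{m+1}$ and conjugate $m$ times. This gives a map $f_m\in\mathcal N_1$ that fixes $F$ pointwise and satisfies
$$\text{for each }n\le m:\qquad f_m=c\,g\,c^{-1}\ \text{ for some }c\in\mathcal V_n,\ g\in\mathcal N_{n+1}.\tag{3}$$

By Montel's theorem, a subsequence of $(f_m)$ converges locally uniformly on $W_{\rho_1}$. We call its limit $f$ a *limit of the tower*. It is holomorphic on $W_{\rho_1}$ and within $\varepsilon_1$ of $R_{\alpha_1}$. It preserves $\omega$ and fixes $F$ pointwise. For small $\varepsilon_1$, Cauchy's estimates show that it restricts to an analytic diffeomorphism of $M$.

It remains to choose the plugs. This part of the proof involves no complex analysis.

## 6. Averaging with plugs

A *Markov operator* will mean a positive operator on $C(M,\mathbb R)$ that fixes the constants and preserves $\mu$. For a plug $h$ put
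$$P_h\varphi(x)=\int_{\mathbb T}\varphi(R_{-t}hR_tx)\,dt .$$
This is a Markov operator. It satisfies $P_h\ge\frac34\mathrm{Id}$, meaning that $P_h-\frac34\mathrm{Id}$ is positive.

Call an operator $T$ *realizable* if, for every admissible $q$, there are plugs $h_m$ of order $q$ such that $P_{h_m}\varphi\to T\varphi$ uniformly for every $\varphi$. A realizable operator is Markov and satisfies $T\ge\frac34\mathrm{Id}$.

**Lemma 7.** *Take an angle chart, a point $b_0\in U$ and a vector $e\in\mathbb R^{d-1}$. There are a realizable operator $T$ and constants $c,s_0>0$ such that*
$$T\varphi(j(\theta,b))\ge c\int_{-s_0}^{s_0}\varphi(j(\theta,b+se))\,ds$$
*for all $\varphi\ge0$, all real $\theta$, and all $b$ near $b_0$.*

*Proof.* Choose a linear form $\ell$ and an allowed bivector $\Pi$ with $\Pi\,d\ell=(0,e)$. In the symplectic case this determines $\ell$. In the volume case take $\ell=\theta$.

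Let $G(\xi,y,b)$ be smooth, compactly supported in $\mathbb T\times(-\frac18,\frac18)\times U$, and equal to $\xi^2/2$ near $(0,0,b_0)$. Given $q$, let $h_m$ be the plug of order $q$ defined by
$$\psi_m(\theta,b)=\frac1m\,G(\xi,\theta/L,b),\qquad \xi=m\,\ell(\theta,b)+\sqrt m\,\theta .$$

By the antisymmetry of $\Pi$, along the flow of $X_{\psi_m}$ we have
$$\dot\xi=-\partial_eG+O(m^{-1/2}),\qquad\dot\theta=O(m^{-1/2}),\qquad\dot b=(\partial_\xi G)\,e+O(m^{-1/2}).$$
Here $q$ is fixed, and $\partial_e$ acts on the variable $b$. Put $y=\theta/L$. As $m\to\infty$, the time-one map of this system converges uniformly to a map that fixes $\theta$ and sends $b$ to $b+\Delta(\xi,y,b)e$. The function $\Delta$ is continuous and independent of $q$. It equals $\xi$ near $(0,0,b_0)$.

By (A2), a point $x\in M$ has at most $k$ preimages $(\theta_i,b_i)$ in $[0,1)\times U$. Each corresponds to one passage of $(R_tx)_{t\in\mathbb T}$ through each of the $q$ boxes. During a passage, $\xi$ is an affine function of $y$ whose slope tends to infinity in absolute value. So $(\xi,y)$ equidistributes, uniformly in $x$. Since $qL=1/k$, the functions $P_{h_m}\varphi$ converge uniformly to
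$$T\varphi(x)=\varphi(x)+\frac1k\sum_i\int_{-1/8}^{1/8}\int_{\mathbb T}\Big[\varphi\big(j(\theta_i,b_i+\Delta(\xi,y,b_i)e)\big)-\varphi(x)\Big]\,d\xi\,dy .$$

This operator does not depend on $q$, so it is realizable. For $\varphi\ge0$, the negative terms add up to at most $\varphi(x)/4$ in absolute value. The inequality follows by keeping only the region where $(\xi,y)$ is near $(0,0)$. ∎

**Lemma 8.** *For every compact connected set $Q\subset M\setminus F$, there are a finite product $T$ of realizable operators and a constant $c>0$ such that*
$$T\varphi(x)\ge c\int_Q\varphi\,d\mu\qquad(x\in Q,\ \varphi\ge0).\tag{4}$$

*Proof.* Write a point of $Q$ as $j(\theta_0,b_0)$, with $j$ and $\lambda$ as in Lemma 1. Choose a basis $e_1,\dots,e_{d-1}$ such that $\lambda$ is non-constant on $b_0+\mathbb Re_1$.

Starting from $(\theta,b)$, make the following moves:

1. move by $se_1$ in the chart $j$;
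2. move by $s'e_1$ in the chart $j^\lambda$;
3. move successively by $s_1e_1,\dots,s_{d-1}e_{d-1}$ in the chart $j$.

In the coordinates of $j$, the endpoint is
$$\Big(\theta+\lambda(b+(s+s')e_1)-\lambda(b+se_1),\ \ b+(s+s')e_1+\sum s_ie_i\Big).$$

There are arbitrarily small $s$ with $\partial_{e_1}\lambda(b_0+se_1)\neq0$. Take such an $s$, put $s_1=-s$, and set the other parameters to zero. Then the endpoint is the starting point. For $(\theta,b)$ near $(\theta_0,b_0)$, the map from parameters to endpoints is a submersion at this parameter value.

Let $S$ be the product of the $d+1$ corresponding operators from Lemma 7. It follows that there are a neighbourhood $V$ of $j(\theta_0,b_0)$ and $c'>0$ such that $S\varphi\ge c'\int_V\varphi\,d\mu$ on $V$, for all $\varphi\ge0$.

Cover $Q$ by finitely many such sets $V_1,\dots,V_l$, with operators $S_1,\dots,S_l$. Any two of these sets are joined by a chain of at most $l$ successively overlapping ones. Each $S_i$ dominates a positive multiple of the identity. Hence $T=(S_1\cdots S_l)^l$ dominates a positive multiple of the product along any such chain. This gives (4). ∎

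Write $A\varphi=\int_{\mathbb T}\varphi\circ R_t\,dt$. On $M\times M$, let $A$ denote the average over the diagonal action, and let $\|\cdot\|$ be the norm of $L^2(\mu\times\mu)$. Put
$$\mathfrak m(\varphi)=\max\Big(\int\varphi\,d\mu,\ \max_F\varphi\Big),$$
omitting the second term if $F=\emptyset$. Note that $\mathfrak m(\varphi\circ c)=\mathfrak m(\varphi)$ for $c\in\mathcal G$.

**Proposition 9.** *Let $\eta>0$, and let a finite tower be given. Either of the following can be achieved by adding finitely many levels. In both statements, $c$ ranges over the product $\mathcal U_{n+1}\circ\dots\circ\mathcal U_{n'}$ of the new neighbourhoods.*

**(a)** *For a given precompact set $\mathcal F\subset C(M,\mathbb R)$: $\ \max A(\varphi\circ c)\le\mathfrak m(\varphi)+\eta$ for all $\varphi\in\mathcal F$ and all $c$.*

**(b)** *For a given precompact set $\mathcal F\subset C(M\times M,\mathbb R)$ of functions with mean zero: $\ \|A(\Phi\circ(c\times c))\|\le\eta$ for all $\Phi\in\mathcal F$ and all $c$.*

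*Proof.* By scaling, assume that all functions in $\mathcal F$ are bounded by $1$. Fix a small $\eta'>0$. Let $Q$ be the complement of a thin open tubular neighbourhood of $F$, with $\mu(Q)>1-\eta'$. It is connected, because $F$ has codimension at least two. Let $T=T_m\cdots T_1$ satisfy (4) with constant $c_*$, where each $T_i$ is realizable.

**Proof of (a).** We take the neighbourhood of $F$ so thin that $A\varphi\le\max_F\varphi+\eta'$ off $Q$, for all $\varphi\in\mathcal F$.

Let $\nu$ be a probability measure with $T^*\nu=\nu$. We claim that $\nu|_Q$ is a multiple of $\mu|_Q$. Let $a\ge0$ be maximal with $\nu|_Q\ge a\mu|_Q$, and let $\sigma$ be the positive part of $\nu-a\mu$. Then $T^*\sigma\ge\sigma$, and the two measures have equal mass, so $T^*\sigma=\sigma$. By (4), $\sigma\ge c_*\sigma(Q)\mu|_Q$. The maximality of $a$ forces $\sigma(Q)=0$, which proves the claim. It follows that
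$$\int A\varphi\,d\nu\le\mathfrak m(\varphi)+2\eta'\qquad(\varphi\in\mathcal F).$$

We can write $T=a'\,\mathrm{Id}+(1-a')T'$, with $0<a'<1$ and $T'$ Markov. The binomial formula then shows that $T^{l+1}-T^l\to0$ in operator norm. So, for any points $x_l$, every weak limit of $(T^*)^l\delta_{x_l}$ is fixed by $T^*$. Since $\mathcal F$ is precompact, there is $l$ with
$$\max T^lA\varphi\le\mathfrak m(\varphi)+3\eta'\qquad(\varphi\in\mathcal F).\tag{5}$$

We now realize each $T_i$ by one level. Put $A_q\varphi=\frac1q\sum_{i'=0}^{q-1}\varphi\circ R_{i'/q}$. For a plug $h$ of order $q$,
$$A(\varphi\circ h)=A\big((A_q\varphi)\circ h\big),\qquad A\big((A\varphi)\circ h\big)=P_hA\varphi .\tag{6}$$
Choose $q$ large by rule 1, so that $A_q\varphi$ is close to $A\varphi$. Then choose $h$ so that $P_hA\varphi$ is close to $T_iA\varphi$. Then choose the neighbourhood $\mathcal U$ of $h$ small. In this way $A(\varphi\circ c)$ is as close as we wish to $T_iA\varphi$, uniformly for $\varphi\in\mathcal F$ and $c\in\mathcal U$.

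The family of all these functions $\varphi\circ c$ is again precompact, so the step can be repeated. After $lm$ levels, $A(\varphi\circ c)$ is within $\eta'$ of $T^lA\varphi$. With $\eta'=\eta/4$, inequality (5) gives (a).

**Proof of (b).** For a plug $h$ of order $q$, put
$$P_h^{(2)}\Phi(x,x')=\int_{\mathbb T}\Phi(R_{-t}hR_tx,\ R_{-t}hR_tx')\,dt .$$
For at least half of the times $t$, neither point is moved. So $P^{(2)}_h=\frac12(\mathrm{Id}+P')$, where $P'$ is a Markov operator on $M\times M$ and hence an $L^2$ contraction. The parallelogram law gives
$$\|\Phi-P^{(2)}_h\Phi\|^2\le\|\Phi\|^2-\|P_h^{(2)}\Phi\|^2.\tag{7}$$

Let $V_s\Phi(x,x')=\Phi(x,R_sx')$. The map $R_{-t}hR_t$ has period $1/q$ in $t$, so
$$P_h\otimes P_h=q\int_0^{1/q}V_sP_h^{(2)}V_{-s}\,ds .$$
Consequently
$$\|\Phi-(P_h\otimes P_h)\Phi\|\le\|\Phi-P_h^{(2)}\Phi\|+2\sup_{|s|\le1/q}\|V_s\Phi-\Phi\|.\tag{8}$$
The last term tends to zero as $q\to\infty$, uniformly on precompact sets.

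The identities (6) hold on $M\times M$, with $h\times h$ and $P_h^{(2)}$. Also, if $P_h\to T_i$ strongly, then $P_h\otimes P_h\to T_i\otimes T_i$ strongly. Choose $q$, $h$ and $\mathcal U$ in the same order as before, and write
$$\bar\Phi=A\Phi,\qquad\bar\Phi'=A(\Phi\circ(c\times c)).$$
Apply (7) and (8) to $\bar\Phi$. For any prescribed $\epsilon>0$, we obtain one level such that, for all $\Phi\in\mathcal F$ and $c\in\mathcal U$,
$$\max\big(\|\bar\Phi-\bar\Phi'\|^2,\ \|\bar\Phi-(T_i\otimes T_i)\bar\Phi\|^2\big)\le\|\bar\Phi\|^2-\|\bar\Phi'\|^2+\epsilon.\tag{9}$$

Run through the cycle $T_1,\dots,T_m$ a large number $l$ of times, with $\epsilon=\eta'/(lm)$. Fix $\Phi\in\mathcal F$ and one element of each new neighbourhood. Let $\bar\Phi_0,\dots,\bar\Phi_{lm}$ be the successive averages. They have mean zero and are bounded by $1$.

The right-hand sides of (9) are non-negative and sum to at most $2$. So in some cycle they are all at most $2/l$. Let $\bar\Phi$ be the function at the start of that cycle. Every function in the cycle is within $m\sqrt{2/l}$ of $\bar\Phi$. Hence $\|\bar\Phi-(T_i\otimes T_i)\bar\Phi\|\le(2m+1)\sqrt{2/l}$ for each $i$, and therefore
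$$\|\bar\Phi-(T\otimes T)\bar\Phi\|\le m(2m+1)\sqrt{2/l}.$$

Put $\mu_2=\mu\times\mu$, and let $\mathcal K(z,dz')$ be the kernel of $T\otimes T$. It preserves $\mu_2$, so by (4),
$$\begin{aligned}2\langle\bar\Phi-(T\otimes T)\bar\Phi,\bar\Phi\rangle&=\iint(\bar\Phi(z)-\bar\Phi(z'))^2\,\mathcal K(z,dz')\,d\mu_2(z)\\&\ge c_*^2\iint_{Q^2\times Q^2}(\bar\Phi(z)-\bar\Phi(z'))^2\,d\mu_2\,d\mu_2\\&\ge c_*^2\big(2\|\bar\Phi\|^2-16\eta'\big).\end{aligned}$$
By (9), the squared norm grows by at most $\epsilon$ at each later level. Thus
$$\|\bar\Phi_{lm}\|^2\le c_*^{-2}\,m(2m+1)\sqrt{2/l}+9\eta'.$$
Choosing first $\eta'$ small and then $l$ large proves (b). ∎

## 7. Proofs of the main results

*Proof of Theorem A.* Take $W=W_{\rho_1}$. Rationals with admissible denominators are dense. So we can start a tower with $\alpha_1$ close to $\alpha$ and $\varepsilon_1$ small, in such a way that every limit is $\varepsilon$-close to $R_\alpha$ on $W$.

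Let $(\varphi_i)$ be dense in $C(M,\mathbb R)$. Let $(\Phi_i)$ be dense in the mean-zero functions of $C(M\times M,\mathbb R)$. We build the tower in stages $l=1,2,\dots$

At stage $l$, suppose $n$ levels have been built. Apply Proposition 9(a) to the precompact family $\{\varphi_i\circ c:i\le l,\ c\in\mathcal V_n\}$. We obtain $n'>n$ with
$$\max A(\varphi_i\circ c)\le\mathfrak m(\varphi_i)+1/l\qquad(i\le l,\ c\in\mathcal V_{n'}).$$

At the last of these levels, use rule 3 to make the exact denominator $N\ge l$ of $\alpha_{n'+1}$ very large. Then the averages of $\varphi_i\circ c$ along $R_{\alpha_{n'+1}}$-orbits are uniformly close to $A(\varphi_i\circ c)$. Next take $\varepsilon_{n'+1}$ so small that the first $N$ iterates of any $g\in\mathcal N_{n'+1}$ are very close, on $M$, to those of $R_{\alpha_{n'+1}}$.

Since $\mathcal V_{n'}$ is equicontinuous, we can arrange that every map $f=cgc^{-1}$, with $c\in\mathcal V_{n'}$ and $g\in\mathcal N_{n'+1}$, satisfies
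$$\max\frac1N\sum_{s=0}^{N-1}\varphi_i\circ f^s\le\mathfrak m(\varphi_i)+\frac2l\quad(i\le l),\qquad\sup_M|f^N-\mathrm{id}|\le\frac1l.\tag{10}$$

Continue in the same way with Proposition 9(b). We obtain $n''>n'$ and $N'$ such that every $f=cgc^{-1}$, with $c\in\mathcal V_{n''}$ and $g\in\mathcal N_{n''+1}$, satisfies
$$\Big\|\frac1{N'}\sum_{s=0}^{N'-1}\Phi_i\circ(f\times f)^s\Big\|\le\frac2l\qquad(i\le l).\tag{11}$$
This ends stage $l$.

Let $f$ be a limit of the resulting tower. Conditions (10) and (11) are closed under uniform convergence. By (3), $f$ satisfies them for every $l$.

Let $\nu$ be an $f$-invariant probability measure. Integrating (10) and letting $l\to\infty$ gives $\int\varphi\,d\nu\le\mathfrak m(\varphi)$ for every continuous $\varphi$. The functional $\mathfrak m$ is the support function of the compact convex set spanned by $\mu$ and the probability measures on $F$. By the Hahn–Banach theorem, $\nu$ belongs to this set. Conversely, every measure in this set is $f$-invariant. Since $\mu(F)=0$, its extreme points are $\mu$ and the Dirac masses on $F$. This proves statement 1.

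By (11), the orthogonal projection of each $\Phi_i$ onto the $(f\times f)$-invariant functions is zero. So $f\times f$ is ergodic for $\mu\times\mu$, which is statement 2.

By (10), $f^N\to\mathrm{id}$ uniformly along a sequence $N\to\infty$. Every invariant measure is therefore rigid and has zero entropy. The variational principle gives statement 3. ∎

*Proof of Corollary B.* A smooth action of a compact Lie group is smoothly equivalent to an analytic action [Il]. Diffeomorphic closed analytic manifolds are analytically diffeomorphic [Gr]. So we may assume that the action on $M$ is analytic.

Averaging the given volume form produces an invariant analytic volume form of the same total mass. The two forms are related by an analytic diffeomorphism. To see this, apply Moser's argument with the primitive given by Hodge theory for an analytic metric; this primitive is analytic by elliptic regularity.

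Now apply Theorem A. If $F=\emptyset$, the only invariant probability measure is $\mu$. It has full support, so $f$ is minimal. ∎

*Proof of Corollary C.* Take $f$ from Theorem A with $\varepsilon$ small. Every periodic orbit carries an ergodic measure, so the periodic points are exactly the $\ell$ points of $F$.

The moment map is a Morse function with only even indices, so $H^1(M;\mathbb R)=0$. The map $f$ is $C^1$-close to $R_\alpha$, so it is symplectically isotopic to the identity. Hence $f$ is Hamiltonian. ∎
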